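\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,parskip}
\title{Monotone Lagrangian Klein bottles you can count}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\rp}[1]{\mathbf{RP}^{#1}}
\newcommand{\cp}[1]{\mathbf{CP}^{#1}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\maketitle
\begin{abstract}
How many monotone Lagrangian Klein bottles does a del Pezzo surface contain? I show that, up to Hamiltonian isotopy, \(S^2\times S^2\) contains exactly two, and the blow-ups of \(\cp{2}\) at one, two, three and four points contain exactly \(1\), \(2\), \(6\) and \(20\). The cubic surface contains three up to symplectomorphism.
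\end{abstract}

\section{Introduction}

The monotone \(S^2\times S^2\) contains a familiar monotone Lagrangian Klein bottle, which projects to a line of slope \(1/2\) in the moment square \cite{CU,Evans}. It prompts two questions.

\begin{Question}[Uniqueness]\label{q:unique}
Is every monotone Lagrangian Klein bottle in the same \(\ZZ/2\)-homology class Hamiltonian isotopic to this one?
\end{Question}

\begin{Question}[Classification]\label{q:class}
What are the monotone Lagrangian Klein bottles in the other del Pezzo surfaces?
\end{Question}

For tori, uniqueness fails badly: Vianna \cite{Vianna} found infinitely many monotone tori in \(S^2\times S^2\). Klein bottles turn out to be more rigid. The answer to Question \ref{q:unique} is yes, and I will answer Question \ref{q:class} in every degree \(d\geq3\), leaving out one homology class in degree \(4\) (Theorem \ref{thm:main}). Each of these Klein bottles lies over a circle in the base of a conic bundle, and is determined by the way the circle separates the singular fibres.

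I will first construct the examples, then prove that there are no others.

\subsection{Acknowledgements}

The starting point is the idea behind Evans's nonsqueezing theorem \cite{Evans}, which builds on work of Mohnke \cite{Mohnke}. One stretches the neck around a flat Klein bottle, follows the leaf of a ruling through a point off the one-sided geodesics, and constrains its limit using quantisation of area and the mod \(2\) intersection number with the bottle. Evans gets a contradiction this way; I use the limit to build a fibration.

The passage from planes to a fibration follows Dimitroglou Rizell, Goodman and Ivrii \cite{DGI}. Testing a second building against a broken ruling is a technique of Hind and Kerman \cite{HK}. The final inflation is modelled on the work of Cieliebak and Schwingenheuer on fibred tori \cite{CS}, with a bisection in place of their two sections.

\section{The classification question}

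\subsection{Review}

\begin{Definition}
Throughout, \(X\) is a del Pezzo surface of degree \(d\geq3\), with a K\"ahler form \(\omega\) in the class \(c=c_1(X)\). We identify classes with their Poincar\'e duals. A Lagrangian \(K\) is {\em monotone} if \(\omega=\mu/2\) on \(\pi_2(X,K)\), where \(\mu\) is the Maslov class. By the Hurewicz theorem, this then holds on \(H_2(X,K;\ZZ)\). An integral class \(E\) is {\em exceptional} if \(E^2=-1\) and \(c\cdot E=1\). An integral class \(F\) is a {\em conic class} if \(F^2=0\) and \(c\cdot F=2\).
\end{Definition}

\begin{Remark}
Earlier work on Lagrangian Klein bottles is mostly about existence.
\begin{enumerate}
\item The class \([K]\in H_2(X;\ZZ/2)\) has Pontryagin square zero (Audin \cite{Audin}) and is nonzero (Shevchishin \cite{Shev}, Nemirovski \cite{Nem}).
\item Evans \cite{Evans} and Adaloglou and Evans \cite{AE} found sharp constraints on the symplectic form. Dai, Hao and Ning \cite{DHN} construct Klein bottles in irrational ruled surfaces.
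\item The closest uniqueness result is the recent theorem of Gao, Wu and Yuan \cite{GWY} that every closed exact Lagrangian in \(T^*K\) is Hamiltonian isotopic to the zero-section. We will not need it.
\end{enumerate}
There are uniqueness theorems for spheres and projective planes in rational surfaces \cite{Hind,LW,BLW}. I know of none for Klein bottles in a closed manifold.
\end{Remark}

\begin{Remark}\label{rmk:facts}
We will use the following standard facts.
\begin{enumerate}
\item (Hodge index.) Every \(A\in H_2(X;\QQ)\) satisfies \(dA^2\leq(c\cdot A)^2\), with equality only for multiples of \(c\). If \(A\) is orthogonal to a conic class then \(A^2\leq0\).
\item A conic class \(F\) has exactly \(n=8-d\) decompositions \(F=E_i+E_i'\) into exceptional classes, which we call its {\em singular fibres}. The lattice \(\Lambda=\langle E_1,\dots,E_n\rangle^\perp\) is that of \(S^2\times S^2\) or of the one-point blow-up of \(\cp{2}\). Exchanging \(E_1\) and \(E_1'\) exchanges these cases.
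\item An isometry between the homology lattices of monotone del Pezzo surfaces which preserves \(c\) is induced by a symplectomorphism \cite{McDuffIso,LW}.
\item If \(d\geq5\), a symplectomorphism of \(X\) acting trivially on homology is Hamiltonian \cite{Gromov,LLW}.
\item If \(A\) is the class of an embedded symplectic sphere and \(A^2\geq-1\) then, for any tame \(J\), there is a genus zero stable map in the class \(A\) through any \(c\cdot A-1\) points \cite{McDuffRuled,WendlBook}.
\end{enumerate}
\end{Remark}

\begin{Lemma}\label{lma:class}
The class of a Lagrangian Klein bottle in \(X\) is the reduction of a unique conic class, unless \(d=4\) and it is \(w_2(X)\).
\end{Lemma}
\begin{proof}
We list the nonzero classes of Pontryagin square zero. In \(S^2\times S^2\) they are the two factors. In a blow-up of \(\cp{2}\) with standard basis \(h,e_i\) they are, up to reordering,
\[h+e_1,\qquad e_1+\dots+e_4,\qquad h+e_1+\dots+e_5.\]
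These are the reductions of \(h-e_1\), \(2h-e_1-\dots-e_4\) and, if \(d=3\), \(3h-e_1-\dots-e_5-2e_6\). If \(d=4\) the third class is \(w_2\).

If two conic classes satisfy \(F-F'=2A\neq0\) then \(c\cdot A=0\), so \(A^2\) is even and negative. Then \((F+F')^2=-4A^2\geq8>16/d\), contradicting the Hodge index inequality.
\end{proof}

\subsection{Conic bundles}

Fix a conic class \(F\). A {\em splitting} is an unordered partition of its \(n\) singular fibres into two sets, which may be empty.

\begin{Definition}\label{dfn:adapted}
A {\em conic bundle adapted to} a Lagrangian Klein bottle \(K\) consists of a smooth map \(\pi\colon X\to S^2\) and an embedded symplectic sphere \(C\subset X\setminus K\) in the class \(c-F\), such that:
\begin{enumerate}
\item The regular fibres are symplectic spheres in the class \(F\), and there are \(n\) singular fibres. Over a disc \(\Delta\) around each singular value, \(\pi\) is the projection from the blow-up of \(\Delta\times\cp{1}\) at \((0,0)\), with \(\omega\)-tame complex structure, and \(C\) is the proper transform of \(\Delta\times\{0,\infty\}\).
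\item \(C\) is positively transverse to the fibres except at two points. Near these there are coordinates \((z,w)\), compatible with the orientations of base and fibre, in which \(\pi=z\) and \(C=\{z=w^2\}\).
\item \(K\) is a circle bundle over an embedded circle of regular values. Each of its circles separates the two points of \(C\) in that fibre.
\end{enumerate}
\end{Definition}

\begin{Remark}\label{rmk:basis}
The circle \(\pi(K)\) cuts the base into hemispheres \(B_\pm\), so it defines a splitting. Since \(K\) is nonorientable, the monodromy around \(\pi(K)\) exchanges the two points of \(C\). Hence each hemisphere contains one branch value of \(\pi|_C\).

Let \(F_\pm\) be fibres over the two hemispheres. A lift of \(\pi(K)\) to \(K\) bounds a disc over \(B_+\), which has intersection number one with \(F_+\) and zero with \(F_-\). It follows that \(C,F_+,F_-,E_1,\dots,E_n\) is a basis of the \((n+3)\)-dimensional space \(H_2(X\setminus K;\RR)\cong H^2(X,K;\RR)\).
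\end{Remark}

\begin{Lemma}\label{lma:model}
Every splitting comes from a conic bundle adapted to a monotone Klein bottle \(K_0\), with \([K_0]=F\bmod2\) and
\begin{equation}\label{eq:maslov}
\mu/2=C+\tfrac12(F_++F_-)\in H^2(X,K_0;\RR).
\end{equation}
\end{Lemma}
\begin{proof}
In \(\cp{1}\times\cp{1}\), with coordinates \((z,w)\), set
\[\pi=z,\qquad C=\{w^2=z\},\qquad K_0=\{|z|=1,\ w/\sqrt z\in i\RR\cup\{\infty\}\}.\]
Blow up \(n\leq5\) general points of \(C\), placing them in \(|z|<1\) or \(|z|>1\) according to the splitting. The result is a del Pezzo surface, because five general points of \(\cp{1}\times\cp{1}\) lie on the image of \(C\) under some automorphism. To obtain the one-point blow-up of \(\cp{2}\), blow up one point with \(|z|>1\) and contract the proper transform of its fibre. In all cases we keep the name \(C\) for the transformed curve.

Both sides of \eqref{eq:maslov} restrict to \(c\) on closed classes. They also agree on the disc \(\{|z|\leq1,w=\infty\}\), which has Maslov index \(2-1=1\) and misses \(C\). This proves \eqref{eq:maslov}.

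Near \(|z|=1\), the coordinate \(v=w/\sqrt z\) is defined up to sign, and the anticanonical bundle has a metric whose curvature is the Fubini--Study form in \(v\). Patch this to a positively curved metric using a cut-off function of \(z\). Adding a large area form from the base to the curvature gives a K\"ahler form \(\omega_1\) for which \(K_0\) is Lagrangian.

We now make \(K_0\) monotone. Each \(E_i+E_i'\) equals \(F_+\) or \(F_-\) in relative cohomology. So \eqref{eq:maslov} lies in the interior of the cone generated by the curves \(C,F_\pm,E_i,E_i'\), all of which miss \(K_0\). For small \(\epsilon>0\), the class \(\mu/2-\epsilon[\omega_1]\) is therefore represented by an effective real divisor \(A\) disjoint from \(K_0\), and its absolute class contains a K\"ahler form \(\eta\). Write the current of \(A\) as \(\eta+dd^c\psi\), and let \(\psi'\) be a regularised maximum of \(\psi\) and a very negative constant. Then \(\eta+dd^c\psi'\) is smooth, semipositive, supported near \(A\), and dual to \(A\) relative to \(K_0\). Adding \(\epsilon\omega_1\) gives a K\"ahler form which vanishes on \(K_0\) and has relative class \(\mu/2\).

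The class \([K_0]\) is nonzero and orthogonal to \(F\) and the \(E_i\), so it is \(F\bmod 2\). Remark \ref{rmk:facts}(2,3) lets us transport everything to \((X,\omega)\), matching \(F\) and its labelled singular fibres.
\end{proof}

\begin{Remark}\label{rmk:smooth}
We can move the blown-up points along \(C\) across \(|z|=1\), keeping them in general position. This never disturbs \(K_0\). By Moser's theorem for a family of anticanonical K\"ahler forms, all the splittings are realised within one smooth isotopy class.
\end{Remark}

\section{Classification}

\subsection{Statement}

Let \(K\) be a monotone Lagrangian Klein bottle with \([K]=F\bmod2\). We will see that each of the classes \(E_i,E_i'\) is represented by a symplectic sphere in \(X\setminus K\), uniquely up to isotopy there. We will also see that the sums \(E_i+E_i'\) take at most two values in \(H_2(X\setminus K;\RR)\). Grouping the singular fibres by these values defines the {\em splitting of \(K\)}.

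\begin{Theorem}\label{thm:main}
Let \(F\) be a conic class in a monotone del Pezzo surface of degree at least \(3\). Two monotone Lagrangian Klein bottles in the class \(F\bmod2\) are related by a symplectomorphism acting trivially on homology if and only if they have the same splitting. Every splitting occurs.
\end{Theorem}

There are \(2^{n-1}\) splittings if \(n\geq1\). Lemma \ref{lma:class} and Remark \ref{rmk:facts}(2--4) then give:

\begin{Corollary}
Let \(X_k\) be the monotone \(k\)-point blow-up of \(\cp{2}\). The Hamiltonian isotopy classes of monotone Lagrangian Klein bottles are counted by the following table.
\[\begin{array}{l|ccccc}
&S^2\times S^2&X_1&X_2&X_3&X_4\\\hline
\text{conic classes}&2&1&2&3&5\\
\text{Klein bottles}&2&1&2&6&20
\end{array}\]
Up to symplectomorphism, there are three in the cubic surface \(X_6\), and three in \(X_5\) with \([K]\neq w_2\).
\end{Corollary}

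Remark \ref{rmk:smooth} shows that the knotting is not smooth knotting:

\begin{Corollary}
If \(3\leq d\leq6\) then \(X\) contains smoothly isotopic monotone Lagrangian Klein bottles which are not related by any symplectomorphism.
\end{Corollary}

\begin{Remark}
The proof does not cover degrees \(1\) and \(2\), where \(c-F\) has nonpositive area. Nor does it cover the class \(w_2\) in degree \(4\). That class does occur: blow down \(C\) in one of the examples in the cubic surface.
\end{Remark}

From now on, \(K\) is monotone and \([K]=F\bmod2\).

\subsection{The flat almost complex structure}

Write \(K\) as the quotient of \(\RR^2/\ZZ^2\) by \(\sigma(x,y)=(x+\frac12,-y)\). Let \(p=(p_x,p_y)\) be the momenta and \(M\) the unit cotangent bundle. The angle between \(p\) and \((1,0)\) defines a function \(\theta\colon M\to[0,\pi]\). Its level sets \(T_\theta\) are tori, except for the Klein bottles \(T_0\) and \(T_\pi\).

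Closed Reeb orbits are oriented closed geodesics, and they are Morse--Bott. Each has a displacement vector \(m=(h,j)\), with \(h\in\frac12\ZZ\) and \(j\in\ZZ\), which we normalise so that \(j\geq0\). Call the orbit {\em horizontal} if \(j=0\) and {\em vertical} if \(h=0\). Call it {\em odd} if \(h\notin\ZZ\) and {\em even} otherwise. The odd orbits are the odd covers of the one-sided geodesics \(y=0\) and \(y=\frac12\), in either direction. The {\em sign} of an odd orbit is the sign of \(h\).

Choose a positive function \(\rho\), constant near zero, with \(\rho(r)=r\) for \(r\geq1\). On \(T^*K\) set
\begin{equation}\label{eq:J}
J\partial_x=-\rho(|p|)\partial_{p_x},\qquad J\partial_y=-\rho(|p|)\partial_{p_y}.
\end{equation}
Taking \(\rho(r)=r\) everywhere gives a cylindrical structure on \(T^*K\setminus K=\RR\times M\).

\begin{Lemma}\label{lma:horizontal}
If all the positive ends of a finite-energy curve in \(T^*K\) or \(\RR\times M\) are horizontal, then \(y\) is locally constant on the curve. In particular, its negative ends are horizontal.
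\end{Lemma}
\begin{proof}
The form \(\beta=\arctan(p_y)\,dy\) is \(\sigma\)-invariant. Its derivative is nonnegative on complex lines, and positive unless \(dy\) and \(dp_y\) vanish on the line. The integral of \(\beta\) around a positive end tends to zero because \(dy\to0\). Around a negative end it tends to zero because \(p\to0\). Now apply Stokes's theorem.
\end{proof}

\subsection{Neck-stretching}

Fix a Weinstein neighbourhood of \(K\). Let \(J\) be any compatible almost complex structure on \(X\setminus K\) which equals our cylindrical one near \(K\). We do not need \(J\) to be generic. For large \(t\), define \(J_t\) on \(X\) by using \(e^{-t}\rho(e^tr)\) in \eqref{eq:J} near \(K\). Letting \(t\to\infty\) stretches the neck, so genus zero stable maps in a fixed class subconverge to holomorphic buildings \cite{BEHWZ,CM}.

An {\em outer curve} is a nonconstant connected finite-energy \(J\)-curve of genus zero in \(X\setminus K\), possibly closed. It compactifies to a surface with boundary on \(K\). By monotonicity, it has \(\mu\geq1\). Moreover \(\mu\) has the parity of the number of odd ends, because \(\mu\) reduces to \(w_1(K)\) on the boundary.

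The {\em flux} of a linear combination \(Z\) of outer curves is the sum of \(h\) over its ends, counted with coefficients. If the flux vanishes then \(Z\) determines a class \([Z]\in H_2(X;\QQ)\), with \(c\cdot[Z]=\mu(Z)/2\). The sum of the outer curves of a limit building has zero flux and recovers the original class.

Cut the domain of a building along the ends of its outer curves. This gives a tree of {\em upper} and {\em lower pieces}. No closed geodesic is contractible, so each lower piece has at least two ends.

We define a symmetric bilinear pairing \(Q\) on outer curves as follows. Truncate \(Z\) and \(Z'\) at a small copy of \(M\), and push their ends onto distinct nearby tori \(T_\theta\). For an odd end, we push off its double cover and give it coefficient \(\frac12\). Then \(Q(Z,Z')\) is the intersection number of the resulting rational chains. Parallel geodesics can slide past one another, so \(Q\) is well-defined and constant in families.

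\begin{Lemma}\label{lma:positivity}
Let \(Z,Z'\) be simple outer curves with different images.
\begin{enumerate}
\item \(Q(Z,Z')\) is their algebraic number of intersections if they have no asymptotic orbit in common. It exceeds this number by at least \(\frac12\) if they have ends covering the same orbit.
\item If the ends of \(Z\) have multiplicities \(k_e\) then
\[Q(Z,Z)\geq\tfrac12\mu(Z)-\chi(Z)+\tfrac12\textstyle\sum_e(k_e-1),\]
and equality implies that \(Z\) is embedded.
\end{enumerate}
\end{Lemma}
\begin{proof}
This is the intersection theory of punctured curves \cite{Sief08,Sief11,WendlAT}, written in the flat framing. In (1), \(Q\) is the intersection count plus the linking numbers of the ends. In (2), it is the normal Chern number \(\mu/2-\chi\), plus twice the count of singularities, plus the writhe of the ends. Linking numbers and writhes are sums of winding numbers of differences of sheets. A \(k\)-fold end contributes \(k-1\) such terms to the writhe. Each difference is asymptotic to a decaying eigenfunction of the asymptotic operator.

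For an even orbit, the two modes of winding zero come from translating the orbit cylinder in the transverse position and momentum. In cylindrical coordinates they have sizes \(1\) and \(1/|p|\), so neither decays at a negative end. By monotonicity of winding, decaying modes wind at least once. For an odd orbit we pass to the double cover, and find that they wind at least half a time.
\end{proof}

The next formula is an analogue of the polygon area formula of \cite{HS}.

\begin{Lemma}\label{lma:topology}
Let \(Z,Z'\) be combinations of outer curves with zero flux.
\begin{enumerate}
\item Summing over the ends \(e\) of \(Z\) and \(e'\) of \(Z'\), with coefficients,
\[[Z]\cdot[Z']=Q(Z,Z')+\sum_{\theta(e')<\theta(e)}|m_e\wedge m_{e'}|.\]
\item If \(Z\) has integer coefficients and its boundary vanishes in \(H_1(K;\ZZ)\), then \([Z]\) is integral and \([Z]\cdot[K]\) is the number of odd ends of negative sign, modulo \(2\).
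\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Close up \(Z'\) by a rational chain in \(M\) which crosses \(T_\theta\) in the class \(\sum_{\theta(e')<\theta}m_{e'}\). This is possible because the total class is vertical, so it bounds rationally near \(T_\pi\). Close up \(Z\) in a smaller copy of \(M\). The intersections not counted by \(Q\) occur where the ends of \(Z\) cross the first chain. They give the stated sum, up to a universal sign. The sign is fixed by the holomorphic cylinders \(\{x=p_x=0\}\) and \(\{y=p_y=0\}\) in \(T^*K\), which meet once positively.

(2) Close up \(Z\) by a chain in \(T^*K\) transverse to \(K\). This shows that the sum of the ends is homologous in \(M\), modulo \(2\), to \([Z]\cdot[K]\) cotangent circles. Now intersect with \(T_\pi\). A cotangent circle meets it once. An orbit has nonzero intersection number with it exactly when it lies in \(T_\pi\) and reverses the normal direction, that is, when it is odd and negative.
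\end{proof}

\subsection{SFT limit analysis}

\begin{Lemma}\label{lma:exceptional}
Each class \(E_i\) or \(E_i'\) contains an embedded \(J\)-holomorphic sphere in \(X\setminus K\). Any two embedded symplectic spheres in \(X\setminus K\) representing this class are isotopic in \(X\setminus K\).
\end{Lemma}
\begin{proof}
A limit building in this class has total Maslov index \(2\). If it has any ends, its tree has at least two leaves, so its outer curves are two planes of Maslov index \(1\). Their ends are odd and of opposite signs. This contradicts Lemma \ref{lma:topology}(2), since \(E_i\cdot F=E_i'\cdot F=0\). So the limit is a sphere in \(X\setminus K\), and it is embedded by adjunction.

Given two symplectic spheres, choose a path \(J^s\) of our almost complex structures whose endpoints make them holomorphic. The class has minimal area, so it contains a unique \(J^s_t\)-sphere, which is embedded and varies smoothly with \(s\). By compactness and the first paragraph, all of these spheres miss \(K\) when \(t\) is large.
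\end{proof}

We write \(E_i,E_i'\) for these \(J\)-spheres.

\begin{Lemma}\label{lma:family}
Let \(P\) be an outer plane with \(\mu(P)=2\) and \(Q(P,P)=0\), whose end lies in a torus \(T_\theta\) with \(0<\theta<\pi\).
\begin{enumerate}
\item \(P\) belongs to a circle of disjoint embedded planes, one for each simple orbit in \(T_\theta\). They foliate a hypersurface in \(X\setminus K\).
\item This family can be modified arbitrarily close to \(K\) so that the planes agree with orbit cylinders near \(K\), while remaining symplectic and foliating a hypersurface.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let \(\mathcal{M}\) be the component of the moduli space containing \(P\). Its planes are simple, since a plane of Maslov index \(1\) has a horizontal end. By Lemma \ref{lma:positivity}(2) they are embedded and have simple ends. They have index \(1\) and normal Chern number \(c_N=0\). If the orbit is fixed, they have index \(0\) and \(c_N=-1\). An immersed curve is regular whenever its index exceeds \(c_N\) \cite{WendlAT}. Hence \(\mathcal{M}\) is a \(1\)-manifold, and its map to the circle of orbits is a local diffeomorphism.

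Consider a limit of planes in \(\mathcal{M}\). By Lemma \ref{lma:horizontal}, some outer curve has a nonhorizontal end. Suppose there are two outer curves. Both have Maslov index \(1\), so both have an odd end. As the building is a tree, one is a cylinder and the other is a plane, and their odd ends are joined by an annulus in \(\RR\times M\). These ends have opposite signs, so their sum has odd intersection with \(T_\pi\) and cannot bound. Hence there is one outer curve, which must be a plane. The levels below it are trivial cylinders, because homotopic geodesics have equal length. So \(\mathcal{M}\) is compact.

By Lemma \ref{lma:positivity}(1), distinct planes in \(\mathcal{M}\) are disjoint and have distinct asymptotes. A nonzero normal variation tends to a nonzero constant at the puncture. Its zeros count positively and sum to \(\mu/2-\chi=0\), so it has none. This proves (1).

Near \(K\), the planes are graphs over their orbit cylinders. The graphing functions decay exponentially in cylindrical coordinates, together with their derivatives along the planes and along \(\mathcal{M}\). Cutting them off far down the end proves (2), as in \cite[Section 5]{DGI}.
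\end{proof}

\begin{Remark}\label{rmk:separate}
The planes approach each point of \(K\) from two directions, so their union with \(K\) is a closed topological hypersurface. It separates \(X\), because \(X\) is simply connected. Near \(K\), the directions with angle less than \(\theta\) lie on one side, and those with greater angle lie on the other.
\end{Remark}

The next two lemmas exclude limits which the intersection formulae allow.

\begin{Lemma}\label{lma:nohorizontal}
There is no embedded outer plane of Maslov index \(2\) which has a simple horizontal end and misses all the \(E_i\).
\end{Lemma}
\begin{proof}
Straighten the end of such a plane and truncate it. Its boundary bounds a M\"obius strip in a small copy of \(T_0\) or \(T_\pi\). The union is an embedded \(R\cong\rp{2}\). Both parts have normal Euler number zero in the flat framing, so \(e(R)=0\). The Pontryagin square of \([R]\) is \(e(R)+2\chi(R)=2\bmod4\) \cite{Yamada}. However, \(R\) misses \(K\) and the \(E_i\), so \([R]\) lies in \(\Lambda/2\Lambda\) and is orthogonal to \(F\). Thus \([R]\) is \(0\) or \(F\), and both have Pontryagin square zero.
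\end{proof}

\begin{Lemma}\label{lma:nodiagonal}
We cannot have \(F=[P+D_1+D_2]\), where \(P\) is a plane as in Lemma \ref{lma:family} with end \((-1,j)\), and \(D_1,D_2\) are outer planes with odd ends of positive sign and \(Q(P,D_1)=Q(P,D_2)=0\).
\end{Lemma}
\begin{proof}
Let \(N\) be the union of \(K\) and the straightened family of planes through \(P\). It cuts \(X\) into \(U\) and \(V\), where \(V\) contains \(D_1\) and \(D_2\). Since \(F\cdot E_i=0\), positivity of intersections shows that each \(E_i\) misses \(N\).

We compare \(U\) with a model. Put \(m_\pm=(-1,\pm j)\), take the toric orbifold with moment wedge \(\{\langle m_\pm,p\rangle\leq1\}\), and divide by \(\sigma\). The quotient is \(\CC^2/\Gamma\), where \(\Gamma\) is generated by
\[(z_1,z_2)\mapsto(e^{\pi i/j}z_1,e^{-\pi i/j}z_2)\quad\text{and}\quad(z_1,z_2)\mapsto(iz_2,iz_1).\]
It contains a copy of \(K\) over \(p=0\), and a circle of symplectic planes over the ray through \(m_+\). Their union \(N'\cong S^3/\Gamma\) bounds a cone neighbourhood of the singular point, on the side corresponding to \(U\). Let \(U'\) be the minimal resolution of this neighbourhood. Since \(\Gamma\subset SU(2)\), it is a negative definite plumbing of \(b\geq1\) spheres, with \(c_1=0\).

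The identification of \(N\) with \(N'\) near \(K\) extends over the planes, since \(\mathrm{Diff}(D^2,\partial)\) is contractible, and then over neighbourhoods. The almost complex structures are homotopic under this identification. Indeed, we can choose them to agree near \(K\) and to make the tangent spaces of the planes complex, and this determines them up to a contractible choice. Thus \(U'\cup V\) is a closed almost complex manifold. Both it and \(X\) satisfy \(c_1^2=2\chi+3\operatorname{sign}\). As \(N\) is a rational homology sphere, all three terms are additive, so
\[c_1^2-2\chi-3\operatorname{sign}\]
takes the same value on \(U\) and \(U'\). On \(U'\) the value is \(b-2\).

There is an orthogonal decomposition \(H_2(X;\QQ)=H_2(U;\QQ)\oplus H_2(V;\QQ)\), and each \(E_i\) lies in one summand. So \(\Lambda\otimes\QQ\) decomposes accordingly. The isotropic class \(F\) is carried by \(K\cup P\cup D_1\cup D_2\subset V\), so all of \(\Lambda\) lies in the second summand. Hence \(H_2(U;\QQ)\) has a basis consisting of \(r\) of the \(E_i\). Also \(b_1(U)=b_3(U)=0\) by Mayer--Vietoris. The value on \(U\) is therefore \(-r-2(1+r)+3r=-2\), a contradiction.
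\end{proof}

\begin{Lemma}\label{lma:vertical}
There is an outer plane \(u\) with a vertical end such that \(\mu(u)=2\), \(Q(u,u)=0\) and \([u]=F/2\).
\end{Lemma}
\begin{proof}
As in \cite{Evans}, take a limit of curves in the class \(F\) through a point \(k\in K\) with \(y(k)=\frac14\). Let \(Z\) be the sum of its outer curves, and let \(G\) be the lower piece containing \(k\). Applying Lemma \ref{lma:horizontal} level by level gives:
\begin{quote}
\((*)\) If all the ends of \(G\) are horizontal, then they all cover the geodesic \(y=\frac14\). In particular, \(G\) always has an even end.
\end{quote}

Give a piece with \(s\) ends the weight \(\mu+s-2\) if it is upper, and \(s-2\) if it is lower. The weights are nonnegative and sum to \(\mu(F)-\chi(S^2)=2\). The weight of a piece has the parity of its number of even ends. The even ends form the edges of a nonempty forest, which has at least two leaves. So two pieces have weight \(1\), and the rest have weight \(0\).

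An upper piece of weight \(0\) is a plane \(D\) with \(\mu=1\) and an odd end. An upper piece of weight \(1\) is either a plane \(P\) with \(\mu=2\) and an even end, or a cylinder \(Y\) with \(\mu=1\) and one end of each parity. Thus \(G\) is either an annulus joining two upper pieces of weight \(1\), or a pair of pants joining one such piece to two planes \(D_1,D_2\). The odd end of each \(Y\) is joined by a lower annulus to a further plane \(D\).

All these curves are simple: if \(P\) were a double cover, its end would cover a one-sided geodesic, against \((*)\). Lemma \ref{lma:positivity} gives
\[Q(D,D)\geq-\tfrac12,\qquad Q(P,P)\geq0,\qquad Q(Y,Y)\geq\tfrac12,\]
with equality only for embedded curves with simple ends. If the end of \(D\) is not simple then \(Q(D,D)\geq\frac12\). Lemma \ref{lma:topology} says that \(Z\) has an even number of negative odd ends, and that
\begin{equation}\label{eq:square}
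0=F^2=Q(Z,Z)+S,
\end{equation}
where \(S\) is the sum of \(|m_e\wedge m_{e'}|\) over unordered pairs of ends. The parity condition excludes \(Z=P+Y+D\), and four cases remain. Reflecting \(x\) reverses all signs, which accounts for the normalisations below.

\begin{enumerate}
\item[(A)] {\em \(G\) is a pair of pants and \(Z=P+D_1+D_2\).} By parity, the odd ends have the same sign, say positive. The end of \(P\) is then \((-h,j)\), with \(h\geq1\) and, by \((*)\), \(j\geq1\). We have \(S=hj\).

If \(D_1\neq D_2\) then \(Q(Z,Z)\geq-1\), so \(h=j=1\). If \(D_1=D_2\) then \eqref{eq:square} forces its end to be simple, so \(h=1\) and \(Q(Z,Z)\geq-2\). The ends sum to zero in \(H_1(K;\ZZ)\), so \(j\) is even and hence \(j=2\). Either way, all our inequalities are equalities. This contradicts Lemma \ref{lma:nodiagonal}.

\item[(B)] {\em \(G\) is a pair of pants and \(Z=Y+D+D_1+D_2\).} The odd ends of \(Y\) and \(D\) have opposite signs. By parity, so do those of \(D_1\) and \(D_2\). At most two of the three planes coincide, so \(Q(Z,Z)\geq\frac12-\frac52=-2\). By \((*)\), the even end of \(Y\) is not horizontal, so \(S\geq2\).

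Equality holds, so all the odd ends are simple. Then \(Y+D\) has zero flux, and its class \(A\) satisfies \(c\cdot A=1\) and \(A^2\geq\frac12-\frac12+1=1\). This contradicts the Hodge index inequality.

\item[(C)] {\em \(G\) is an annulus and \(Z=Y+D+Y'+D'\).} The even ends are \((h,j)\) and \((-h,j)\). We have \(Q(Z,Z)\geq-1\) and \(S\geq4j\), so \(j=0\), \(S=0\) and \(Y\neq Y'\). If \(D\neq D'\), our inequalities give \(Q(Z,Z)\geq0\). If \(D=D'\) they give the same, because \(Y\) and \(Y'\) then share an orbit. So they are equalities: all ends are simple, \(Q(Y,Y)=\frac12\), \(Q(D,D)=-\frac12\) and \(Q(Y,D)=0\), and likewise for \(Y'\) and \(D'\).

If the ends of \(D\) and \(D'\) have opposite signs, then \(A=[Y+Y']\) has \(c\cdot A=1\) and \(A^2\geq1\), which is impossible. Otherwise we may assume that both are positive and that the even end of \(Y\) is \((1,0)\). The boundary of \(Y-D\) then vanishes in \(H_1(K;\ZZ)\). Its class \(A\) has \(c\cdot A=A^2=0\), so \(A=0\). But \(A\cdot[K]=1\) by Lemma \ref{lma:topology}(2).

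\item[(D)] {\em \(G\) is an annulus and \(Z=P+P'\).} The ends are \((\pm h,j)\), so \(S=2|h|j\). Every term of \eqref{eq:square} is nonnegative and therefore vanishes. Since \(F\cdot E_i=0\), the plane \(P\) misses the \(E_i\). Lemma \ref{lma:nohorizontal} now excludes \(j=0\), so \(h=0\). The class \(2[P]-F\) has square zero and is orthogonal to \(c\), so it vanishes.
\end{enumerate}
We are therefore in case (D), and we take \(u=P\).
\end{proof}

Lemma \ref{lma:family} extends \(u\) to a family \(u_s\), \(s\in\RR/\ZZ\), where \(u_s\) is asymptotic to the orbit \(\{x=s,\ p=(0,1)\}\). Let \(H\) be the union of \(K\) and these planes.

\begin{Lemma}\label{lma:bisection}
The class \(c-F\) contains an embedded \(J\)-holomorphic sphere \(C\subset X\setminus K\).
\end{Lemma}
\begin{proof}
This class has square \(d-4\) and Maslov index \(2(d-2)\), and it contains a symplectic sphere by Lemma \ref{lma:model}. Choose \(d-3\) points on distinct planes \(u_s\), and take a limit of stable maps through them. Let \(Z\) be the sum of the outer curves. Since \((c-F)\cdot[u]=1\), Lemma \ref{lma:topology}(1) gives
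\[1=Q(Z,u)+\sum_{h_e>0}h_e.\]
Each outer curve contributes a nonnegative integer to \(Q(Z,u)\), namely its intersection number with a generic \(u_s\).

Suppose that \(Q(Z,u)=0\). Then each outer curve either covers some \(u_s\) or misses \(H\). The point constraints force \(Z\) to contain \(d-3\) of the planes. By Remark \ref{rmk:separate}, the curves missing \(H\) have total flux \(1\) on one side of \(H\) and \(-1\) on the other. Each side therefore has an even number of odd ends, so it has even positive Maslov index. This gives \(\mu(Z)\geq2(d-3)+4\), which is too large.

Hence \(Q(Z,u)=1\) and all ends are vertical. Write \(Z=C+V\), where \(C\) is the outer curve with \(Q(C,u)=1\). It is necessarily simple. We have \([V]\cdot F=0\), so \([V]^2\leq0\). If \(C\) has \(s\) ends, Lemma \ref{lma:positivity}(2) gives
\[s-2\leq[C]^2-c\cdot[C]=-2-c\cdot[V]+[V]^2.\]
As outer curves have positive area, \(V\) is empty and \(s=0\). Equality holds, so \(C\) is embedded.
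\end{proof}

\subsection{Recovering the conic bundle}

\begin{Lemma}\label{lma:adapted}
There is a conic bundle adapted to \(K\).
\end{Lemma}
\begin{proof}
Since \([u]=F/2\), each \(u_s\) meets \(C\) once transversely and misses all the \(E_i,E_i'\). Straighten the planes using Lemma \ref{lma:family}(2). Then \(u_s\) and \(u_{s+1/2}\) join along a circle of \(K\) to form a smooth symplectic sphere in the class \(F\), which equals \(\{x=s,\ p_x=0\}\) near \(K\). These spheres foliate the smooth hypersurface \(H\).

The spheres \(E_i,E_i',C\) meet pairwise once, transversely and positively. After a local isotopy, their intersections are distinct and \(\omega\)-orthogonal \cite[Lemma 2.3]{Gompf}. By the symplectic neighbourhood theorem, a neighbourhood of \(E_i\cup E_i'\) is then isomorphic to a neighbourhood of two adjacent toric divisors in the monotone toric surface of degree \(6\), with \(C\) corresponding to the two neighbouring divisors. Choose a compatible \(J'\) on \(X\) which is the toric complex structure on smaller such neighbourhoods, and which makes \(C\) and the leaves of \(H\) holomorphic.

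A reducible \(J'\)-curve in the class \(F\) consists of two spheres of area \(1\). These are exceptional by adjunction and the Hodge index inequality, so the curve is some \(E_i\cup E_i'\). The other \(J'\)-spheres in the class \(F\) are embedded, and they smoothly fibre the complement \cite{McDuffRuled,WendlBook}. Near \(E_i\cup E_i'\) they are the fibres of the toric conic bundle. This gives \(\pi\), with properties (1) and (3) of Definition \ref{dfn:adapted}.

Since \(C\cdot F=2\), the map \(\pi|_C\) is a branched double cover, with two branch points. At each one, \(C\) and the fibre are \(J'\)-curves with local intersection number two. So \(C\) is a graph \(z=w^2+O(|w|^3)\) in suitable fibred coordinates. Cutting off the error term on a tiny disc keeps \(C\) symplectic and creates no new tangencies. This gives property (2).
\end{proof}

By Lemma \ref{lma:exceptional} and Remark \ref{rmk:basis}, the splitting of \(K\) is well-defined and equals the splitting given by any adapted conic bundle. Let \((K_0,\pi_0,C_0)\) be the example from Lemma \ref{lma:model} with this splitting.

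\begin{Lemma}\label{lma:diffeo}
There is a diffeomorphism \(\Phi\colon(X,K,C)\to(X,K_0,C_0)\) which takes fibres of \(\pi\) to fibres of \(\pi_0\), preserves the orientations of fibre and base, is holomorphic near the singular fibres, and acts trivially on homology.
\end{Lemma}
\begin{proof}
The local models define \(\Phi\) over small discs around the singular values and the two branch values. We choose it to send each component of a singular fibre to the homologous component, and to match the branch values compatibly with the splittings. The induced maps of discs extend to an orientation-preserving diffeomorphism \(\phi\) of the base which takes \(\pi(K)\) to \(\pi_0(K_0)\).

Lift \(\phi\) to a map \(C\to C_0\). Over some of the discs, the lift may differ from \(\Phi\) by the deck transformation. For a disc around a branch value, we correct this by composing \(\phi\) with a Dehn twist around the disc. For a disc around a singular value, we push the disc once around the branch value in its hemisphere.

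Over the remaining points of the base, consider the orientation-preserving diffeomorphisms between corresponding fibres which extend our map \(C\to C_0\). By Smale's theorem, they form a bundle whose fibre retracts onto a circle of rotations. Over \(\pi(K)\), the same is true of those which take \(K\) to \(K_0\); choose a section of these.

Let \(B\) be a hemisphere with its small discs removed. The obstruction to extending our section from \(\partial B\) to \(B\) lies in \(H^2(B,\partial B;\widetilde\ZZ)\), where \(\widetilde\ZZ\) is the local system of fundamental groups. Exchanging the two points of \(C\) reverses rotations, so this local system is nontrivial and the group is \(\ZZ/2\). Inserting a full rotation over \(\pi(K)\) changes the obstruction, so we can extend \(\Phi\) over \(B_+\).

Suppose that the obstruction over \(B_-\) is nonzero. Then \(\Phi\) extends away from one further disc, around which it is the nontrivial loop in \(SO(3)\). Contracting the spheres in the classes \(E_1,\dots,E_n\) in the two fibrations would give the two different \(S^2\)-bundles over \(S^2\). This is impossible, because both have intersection lattice \(\Lambda\).

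So \(\Phi\) extends over \(X\). It fixes \(F\), \(c-F\) and the \(E_i\), which span \(H_2(X;\QQ)\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Symplectomorphisms acting trivially on homology preserve the splitting, by its definition. Every splitting occurs, by Lemma \ref{lma:model}. It remains to isotope \(\Phi\) to a symplectomorphism which still takes \(K\) to \(K_0\).

Let \(\nu\) be the pullback under \(\pi\) of an area form giving each hemisphere area \(\frac12\). It vanishes on \(K\), is nonnegative on \(C\), and has relative class \(\frac12(F_++F_-)\). For large \(R\), let \(\omega_r\) be the piecewise linear path with vertices
\[\omega,\qquad\omega+R\nu,\qquad\Phi^*\omega+R\nu,\qquad\Phi^*\omega.\]
Near the singular fibres, all these forms tame the same complex structure. Elsewhere, they are positive on the fibres and so have positive wedge product with \(\nu\). The outer segments are therefore symplectic, and so is the middle one when \(R\) is large. Along the whole path, \(K\) is Lagrangian and \(C\) is symplectic.

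In particular, \(\omega\) and \(\Phi^*\omega\) define the same Maslov class. By monotonicity, both have relative class \(\mu/2\), and \eqref{eq:maslov} holds for \(K\). Writing \(\tau(r)\) for the coefficient of \(\nu\), we get
\[[\omega_r]=\mu/2+\tau(r)(\mu/2-C)\in H^2(X,K;\RR).\]

Now inflate along \(C\), as in \cite{McDuffIso,LU}. On a family of tubular neighbourhoods of \(C\) disjoint from \(K\), write
\[\omega_r=a_r\sigma_C+d(\varrho\alpha),\qquad d\alpha=-(d-4)\sigma_C.\]
Here \(\sigma_C\) is a form of area one on \(C\), \(a_r=d-2+2\tau(r)\), \(\varrho\) is the area coordinate on the normal discs, and \(\alpha\) is a connection form. Replace \(\varrho\) by \(\varrho-\tau(r)f(\varrho)\), where \(f\) is a nonincreasing cut-off function equal to \(1\) near zero. The new form is symplectic: this is automatic if \(d\geq4\), and for \(d=3\) it follows from \(\tau(r)<a_r\). Its relative class is
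\[[\omega_r]+\tau(r)C=(1+\tau(r))\mu/2.\]

Dividing by \(1+\tau(r)\) gives a path of symplectic forms from \(\omega\) to \(\Phi^*\omega\) which vanish on \(K\) and have constant class in \(H^2(X,K;\RR)\). Its derivative has primitives which pull back to zero on \(K\). The corresponding Moser vector fields are tangent to \(K\), so their flow gives the required isotopy.
\end{proof}

\end{document}
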